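\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The two-phase problem for $p$-harmonic measure]{Oscillation of the Gradient and the Two-Phase Problem for $p$-Harmonic Measure}
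\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35R35, 31C45. Secondary 28A75, 35J92.}
\keywords{two-phase free boundary problems, $p$-harmonic measure, rectifiability}

\begin{abstract}
We prove that the $p$-harmonic measures of two disjoint domains are rectifiable on any set where they are mutually absolutely continuous. No regularity is required of the domains. The two sides may carry different operators of $p$-Laplace type, with different exponents and square Dini coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The harmonic measures on the two sides of a rough surface usually live on different sets, and the two-phase problem asks what it means for the surface when they do not. In the plane the answer is due to Bishop, Carleson, Garnett and Jones \cite{BCGJ} and to Bishop \cite{B1}, who also raised the question in $\rn$ \cite{B2}. Kenig, Preiss and Toro \cite{KPT} showed that, for two-sided NTA domains, the set of mutual absolute continuity has dimension at most $n-1$. The problem was solved by Azzam, Mourgoglou and Tolsa \cite{AMT} and, for arbitrary domains, by the same authors with Volberg \cite{AMTV}: on that set both measures are $(n-1)$-rectifiable. Quantitative two-phase problems were studied in \cite{KT,BE,BEGTZ}.

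The solution in \cite{AMT,AMTV} rests on the Alt-Caffarelli-Friedman formula and on a theorem about Riesz transforms \cite{GT}. Layer potentials extend it to a single linear operator whose coefficients are H\"older continuous \cite{Pu} or of Dini mean oscillation type \cite{MMP}; see also \cite{AzM}. These tools are not available for the $p$-Laplacian, although its boundary measures have been studied extensively (see, e.g. \cite{BL,LN,LNV}). They also break down when the two sides carry different linear operators. In that setting Goering and Skorobogatova \cite{GS} obtained a structure theorem in the spirit of \cite{KPT} for NTA domains. To our knowledge, rectifiability has remained open in both cases.

We settle both. Our main result (Theorem \ref{main}) says that, for any two operators of $p$-Laplace type and any two disjoint domains, the associated measures are $(n-1)$-rectifiable wherever they are mutually absolutely continuous. The exponents $p_+,p_-\in(1,\infty)$ may differ. The dependence on $x$ need only satisfy a square Dini condition, which even for one linear operator allows coefficients that are not Dini continuous. We also extend Tsirelson's three-phase theorem \cite{Ts,TV} to these operators (Corollary \ref{three}).

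Our approach has a parallel in the observation of Bortz and Engelstein \cite{BE} that flatness need not be assumed in a two-phase problem: one can first control the oscillation of the unit normal, by compactness arguments deduce flatness from it, and never impose it as a hypothesis. Our boundaries have no normal to begin with. We use instead the normal to the level sets, that is, the gradient of a suitable difference of the two solutions. Its mean square oscillation turns out to be summable over scales (Theorem \ref{flat}). Where \cite{BE} uses layer potentials, we use an excess decay argument in the manner of De Giorgi, driven by the martingale differences of the Radon-Nikodym derivative. Rectifiability then follows from a criterion of Azzam, Tolsa and Toro \cite{ATT}.

\subsection{Definitions}

Throughout, $n\ge2$, $D\subset\rn$ is open, $B_\rho=B(0,\rho)$ and $s_\pm=\max(\pm s,0)$. Superscripts $\pm$ label the two sides. We begin with the operators.

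\begin{definition}[Operators of $p$-Laplace Type]
Let $1<p<\infty$. We say $\A:D\times\rn\to\rn$ is of $p$-Laplace type if $\A(x,\cdot)$ is continuous, is $C^1$ away from $0$, and for $\xi\neq0$ and $s\ne0$
\begin{equation}\label{struct}
\begin{gathered}
\A(x,s\xi)=|s|^{p-2}s\,\A(x,\xi),\qquad |D_\xi\A(x,\xi)|\le\Lambda|\xi|^{p-2},\\
D_\xi\A(x,\xi)\eta\cdot\eta\ge\Lambda^{-1}|\xi|^{p-2}|\eta|^2 .
\end{gathered}
\end{equation}
We also require that, for some nondecreasing function $\varpi$,
\begin{equation}\label{dini}
|\A(x,\xi)-\A(y,\xi)|\le\varpi(|x-y|)|\xi|^{p-1},\qquad\int_0^1\varpi(s)^2\,\frac{ds}{s}<\infty .
\end{equation}
\end{definition}

The models are $|\xi|^{p-2}\xi$ and $A(x)\xi$, with $A$ elliptic and not necessarily symmetric. Integrating \eqref{struct} gives
\begin{equation}\label{mono}
\begin{gathered}
(\A(x,\xi)-\A(x,\eta))\cdot(\xi-\eta)\ge c(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,\\
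|\A(x,\xi)-\A(x,\eta)|\le C(|\xi|+|\eta|)^{p-2}|\xi-\eta| .
\end{gathered}
\end{equation}
Unless we say otherwise, constants depend only on $n$, $\Lambda$ and the exponents. It is convenient to work with functions rather than domains.

\begin{definition}[Subsolutions and Phases]
A function $u\in W^{1,p}_{loc}(D)$ is a subsolution, with Riesz measure $\mu$, if $\mu\ge0$ is a Radon measure and
\[
\int\A(x,\nabla u)\cdot\nabla\zeta=-\int\zeta\,d\mu\qquad\text{for all }\zeta\in C_c^\infty(D).
\]
A phase is a nonnegative subsolution such that, for the same $\zeta$,
\begin{equation}\label{phase}
\int\A(x,\nabla u)\cdot\nabla(\zeta u)=0 .
\end{equation}
Two phases $u^\pm$, for operators $\A^\pm$ with exponents $p_\pm$, are disjoint if $u^+u^-=0$ a.e.
\end{definition}

\begin{remark}\label{domains}
Let $\Omega$ be open and let $u\ge0$ solve $\dv\A(x,\nabla u)=0$ in $\Omega\cap D$. Assume $u$ vanishes on $\partial\Omega\cap D$, in the sense that $\zeta u\in W^{1,p}_0(\Omega\cap D)$ for all $\zeta\in C_c^\infty(D)$. Testing with $\zeta\min(u/\delta,1)$ and with $\zeta u$ shows that $u$, extended by zero, is a phase. Its Riesz measure lives on $\partial\Omega$ and is called the $\A$-harmonic measure (for the $p$-Laplacian, the $p$-harmonic measure) associated to $u$. If the operator is linear and $u$ is a Green function with pole outside $\overline D$, this is the usual harmonic or elliptic measure.
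\end{remark}

We use the basic theory in \cite[Chapters 3 and 6]{HKM}: the comparison principle, Harnack's inequality, and the fact that nonnegative entire solutions are constant. Subsolutions are taken in their upper semicontinuous representative, $u(x)=\operatorname{ess\,limsup}_{y\to x}u(y)$. If $u$ is a subsolution then so is $(u-k)_+$. Nonnegative subsolutions satisfy
\begin{equation}\label{sup}
\sup_{B(x,sr)}u\le C_s\fint_{B(x,r)}u,\qquad 0<s<1,
\end{equation}
and, with $M=\sup_{B(x,2r)}u$, the Caccioppoli estimates
\begin{equation}\label{cacc}
\int_{B(x,r)}|\nabla u|^p\le Cr^{n-p}M^p,\qquad\mu(B(x,r))\le Cr^{n-p}M^{p-1}.
\end{equation}
Iterating \eqref{sup} shows that
\begin{equation}\label{fast}
\text{if $\{u>0\}$ has density zero at $x$, then }\sup_{B(x,r)}u=O(r^N)\text{ for every }N.
\end{equation}

Next is the conclusion we are after.

\begin{definition}[Rectifiable Measure]
A measure is $(n-1)$-rectifiable if it is absolutely continuous with respect to $\Hn$ and is carried by countably many Lipschitz images of $\mathbb R^{n-1}$.
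\end{definition}

Finally, we need the quantity which plays the role of the oscillation of the normal.

\begin{definition}[Competitors and Excess]\label{defexcess}
Let $u^\pm$ be disjoint phases and $B(x,r)\Subset D$. A competitor at $(x,r)$ consists of numbers $a^\pm>0$ and a unit vector $e$ such that $w=u^+/a^+-u^-/a^-$ satisfies $|\fint_{B(x,r)}w|<r/4$. Its energy is\[
E=\fint_{B(x,r)}G,\qquad G=t^2(1+t)^{p-2},\qquad t=|\nabla w-e|,
\]
where $p=p_+$ on $\{u^+>0\}$ and $p=p_-$ elsewhere. The excess $\E(x,r)$ is the infimum of $E$ over all competitors.
\end{definition}

Note that $G\approx t^2$ where $t\le1$, and $G\approx t^p\ge t$ where $t\ge1$.

\section{Mutual absolute continuity implies small oscillation}

Fix disjoint phases $u^\pm$ with Riesz measures $\mu^\pm$, and set
\[
\sigma=\mu^++\mu^-,\qquad f=\frac{d\mu^+}{d\sigma},\qquad\Gamma=\{0<f<1\}.
\]
Up to null sets, $\Gamma$ is the largest set on which $\mu^\pm$ are mutually absolutely continuous. This section is devoted to the following theorem.

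\begin{theorem}\label{flat}
For $\sigma$-almost every $x\in\Gamma$ there are $\theta\in(0,1)$ and $r_*>0$ such that
\[
\sum_{k\ge0}\E(x,\theta^kr_*)<\infty .
\]
\end{theorem}

\begin{remark}
When $\mu^+=\mu^-$ identically, $u^+-u^-$ solves a transmission problem. Regularity of its free boundary at $\mu^+$-almost every point was proved by Andersson and Mikayelyan \cite{AM} for two linear operators, and by Colombo, Kim and Shahgholian \cite{CKS} for the $(p,q)$-Laplacian. These are the closest precedents for the PDE side of our argument.

The difficulty here is that $f$ is only measurable. Its mean oscillation tends to zero almost everywhere, but need not be square summable over scales. So we cannot estimate the difference of the two measures in total variation, and must use its cancellation (Lemma \ref{mart}).
\end{remark}

A \emph{rescaling} of $(u^+,u^-)$ is a pair $b^\pm u^\pm(z+\rho\,\cdot)$ with $b^\pm,\rho>0$. Its Riesz measures are $(b^\pm)^{p_\pm-1}\rho^{p_\pm-n}$ times the images of $\mu^\pm$ under $y\mapsto(y-z)/\rho$. A \emph{flat pair} is a pair $((y\cdot e)_+,(y\cdot e)_-)$ with $|e|=1$.

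\subsection{Two lemmas on subsolutions}

The first is a compactness lemma. The convergence of gradients is proved as in Boccardo and Murat \cite{BM}.

\begin{lemma}\label{compact}
Let $u_i\ge0$ be locally uniformly bounded subsolutions, on balls exhausting $\rn$, for operators $\A_i$ with the same $p$ and $\Lambda$. Suppose $\A_i(y,\xi)\to\A(\xi)$ locally uniformly, where $\A$ is of $p$-Laplace type. Then a subsequence converges in $L^p_{loc}$ to a subsolution $u$ for $\A$, and
\begin{enumerate}
\item the Riesz measures converge weakly;
\item $\limsup u_i(y_i)\le u(y)$ whenever $y_i\to y$;
\item if $u$ and all the $u_i$ are phases, then $\nabla u_i\to\nabla u$ in $L^p_{loc}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{cacc} we may assume $u_i\to u$ weakly in $W^{1,p}_{loc}$ and strongly in $L^p_{loc}$, and the Riesz measures are locally bounded. Let $T_\delta$ be truncation at $\pm\delta$ and let $\zeta\ge0$ be a cutoff. Testing with $\zeta T_\delta(u_i-u)$ gives
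\[
\limsup_{i\to\infty}\int_{\{|u_i-u|<\delta\}}\zeta\,(\A_i(y,\nabla u_i)-\A_i(y,\nabla u))\cdot\nabla(u_i-u)\le C_\zeta\delta .
\]
By \eqref{mono}, $\nabla u_i\to\nabla u$ locally in measure. Hence $\A_i(y,\nabla u_i)\rightharpoonup\A(\nabla u)$ in $L^{p'}_{loc}$, so $u$ is a subsolution and (1) holds. For (2), apply \eqref{sup} to $(u_i-k)_+$, with $k>u(y)$, in a ball where $u<k$. In case (3), identity \eqref{phase} gives $\int\zeta\A_i(y,\nabla u_i)\cdot\nabla u_i\to\int\zeta\A(\nabla u)\cdot\nabla u$. The integrands are nonnegative and converge in measure, so they converge in $L^1$. Thus $|\nabla u_i|^p$ is locally uniformly integrable, and (3) follows.
\end{proof}

The second lemma says that one side cannot nearly fill a ball centered at a point where the measures are comparable. It matters that we compare the measures only on concentric balls.

\begin{lemma}\label{dg}
For every $L\ge1$ there is $\eta>0$ with the following property. Let $u^\pm\ge0$ be subsolutions in $B_1$ with $u^+u^-=0$ a.e. Assume
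\[
u^-\le L,\qquad\mu^+(B_\rho)\le L\mu^-(B_\rho)\ \text{ for }\rho<1,\qquad|\{u^+<1\}\cap B_1|\le\eta .
\]
Then $u^+\ge1/2$ and $u^-=0$ a.e. in $B_{1/2}$.
\end{lemma}

\begin{proof}
We use De Giorgi's iteration. Let $k_j=\frac12+2^{-j-1}$, $A_j=\{u^+<k_j\}\cap B_{k_j}$, $v=(k_j-u^+)_+$ and $q=\max(p_+,p_-)$. Let $\zeta$ be a radial nonincreasing cutoff which equals $1$ on $B_{k_{j+1}}$, is supported in $B_{k_j}$ and has $|\nabla\zeta|\le C2^j$. Test the subsolution $u^+$ with $\zeta^q(1-v)\ge0$. By Young's inequality,
\[
\int\zeta^q|\nabla v|^{p_+}\le C2^{jq}|A_j|+C\int\zeta^q\,d\mu^+ .
\]
Since $\zeta$ is radial and nonincreasing, $\int\zeta^qd\mu^+\le L\int\zeta^qd\mu^-$. Young's and Caccioppoli's inequalities for $u^-$ give
\[
\int\zeta^qd\mu^-\le C\int\zeta^{q-1}|\nabla u^-|^{p_--1}|\nabla\zeta|\le C_L2^{jq}|\{u^->0\}\cap B_{k_j}|\le C_L2^{jq}|A_j| .
\]
Therefore $\int|\nabla(\zeta^qv)|\le C_L2^{jq}|A_j|$. As $v\ge2^{-j-2}$ on $A_{j+1}$, the Sobolev inequality yields $|A_{j+1}|\le C_L^{j+1}|A_j|^{n/(n-1)}$. So $|A_j|\to0$ if $\eta$ is small.
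\end{proof}

\subsection{Finding one flat scale}

We first treat the pairs which arise as blow-ups. The touching ball argument is modeled on Caffarelli's analysis of regular free boundary points (see \cite{CS}).

\begin{lemma}\label{matched}
Let $v^\pm\ge0$ be subsolutions in $\rn$ for operators $\A^\pm$ which do not depend on $x$. Suppose that $v^+v^-=0$ a.e. and that $v^\pm$ have the same Riesz measure $\mu\ne0$. Then some sequence of rescalings of $(v^+,v^-)$ converges in $L^1_{loc}$ to a flat pair.
\end{lemma}

\begin{proof}
For large $N$, the function $\Psi=|y|^{-N}$ satisfies $D\A^\pm(\xi):D^2\Psi>0$ for all $\xi\ne0$ and $y\neq0$. So positive multiples of $\Psi$ are subsolutions, and negative multiples are supersolutions, away from the origin. Moreover, if $\ell$ is affine and nonconstant, then $\ell-\eps\Psi$ is a supersolution on any given compact set not containing $0$ when $\eps$ is small. Hopf's argument with translates of this barrier gives a strong maximum principle: a subsolution which lies below $\ell$ in a connected open set, and touches it, equals $\ell$.

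\emph{Step 1: a touching ball.} Let $z$ be a Lebesgue point of $v^+$ with Lebesgue value $2\delta>0$. By \eqref{fast}, $\sup_{B(z,\rho)}v^-=O(\rho^m)$ for every $m$. If $m$ is large and $\rho$ is small, Lemma \ref{dg} applies with $L=1$ to $\delta^{-1}v^+(z+\rho\,\cdot)$ and $\rho^{-m}v^-(z+\rho\,\cdot)$. So $v^+>0$ and $v^-=0$ near $z$, and $z\notin\supp\mu$.

Let $B=B(z,\dist(z,\supp\mu))$, which we normalize to be $B_1$. Choose $y_0\in\partial B\cap\supp\mu$ and let $e=-y_0$ be the inner normal there. By Harnack's inequality $v^+>0$ in $B$, so $v^-=0$ in $B$. Comparison with multiples of $\Psi-1$ on annuli gives
\begin{equation}\label{barriers}
v^+\ge c\dist(\cdot,\partial B)\ \text{ in }B,\qquad v^-\le C\dist(\cdot,B)\ \text{ in }B_2 .
\end{equation}
In this proof the constants may depend on $v^\pm$.

\emph{Step 2: linear growth of $v^+$.} Let $y_i\in\partial B$ and $\rho_i\to0$ be such that $v^-\not\equiv0$ in $B(y_i,2\rho_i)$. We claim that
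\begin{equation}\label{linear}
\sup_{B(y_i,\rho)}v^+\le C\rho\qquad\text{for }\rho_i\le\rho\le1/2,
\end{equation}
with $C$ independent of $i$. If not, choose $s_i\in[\rho_i,1/2]$ at which $\rho^{-1}\sup_{B(y_i,\rho)}v^+$ is at least half its supremum, and call this value $m_i$. Along a subsequence $m_i\to\infty$, and so $s_i\to0$. The functions
\[
(m_is_i)^{-1}v^+(y_i+s_i\,\cdot),\qquad s_i^{-1}v^-(y_i+s_i\,\cdot)
\]
are locally uniformly bounded. The Riesz measure of the first is $m_i^{1-p_+}$ times that of the second, so it tends to zero. By Lemma \ref{compact} and \eqref{sup}, the first functions subconverge to a nonzero, nonnegative entire solution, that is, to a positive constant. Lemma \ref{dg}, applied in $B_8$, now shows that $v^-=0$ in $B(y_i,4s_i)$ for large $i$. This is a contradiction.

\emph{Step 3: the blow-up.} Let $b=\limsup v^-(y)/\dist(y,B)$, as $y\to y_0$ from outside $\overline B$. By \eqref{barriers}, $b<\infty$. Suppose $b=0$, and use \eqref{linear} with $y_i=y_0$. A subsequential limit $V$ of $\rho^{-1}v^+(y_0+\rho\,\cdot)$ then has zero Riesz measure, so it is constant. But $c(y\cdot e)_+\le V\le C|y|$, which is impossible. Hence $b>0$.

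Take $z_i\to y_0$ realizing $b$, let $y_i\in\partial B$ be the nearest point to $z_i$, and put $\rho_i=|z_i-y_i|$. By \eqref{barriers} and \eqref{linear}, $\rho_i^{-1}v^\pm(y_i+\rho_i\,\cdot)$ subconverge to subsolutions $V^\pm$ with $V^+V^-=0$ a.e. and
\[
c(y\cdot e)_+\le V^+\le C(1+|y|),\qquad V^-\le b(y\cdot e)_- .
\]
Lemma \ref{compact}(2) gives $V^-(-e)\ge b$. By the strong maximum principle $V^-=b(y\cdot e)_-$, and so $V^+=0$ in $\{y\cdot e<0\}$.

Now use the barrier outside large balls contained in this half-space and tangent to its boundary. Together with the linear growth of $V^+$, this gives $V^+\le C(y\cdot e)_+$. Let $a>0$ be the best constant in this inequality. We repeat the last argument for $V^+$, along points realizing $a$. The translations and dilations involved leave $V^-$ unchanged, and the limit is $(a(y\cdot e)_+,b(y\cdot e)_-)$. A diagonal argument finishes the proof.
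\end{proof}

We now describe the points at which we work. Fix the usual $3^n$ shifted dyadic grids. There is $c_0=c_0(n)>0$ such that for each $(x,r)$ we may choose a cube $Q(x,r)$ from one of these grids with
\[
B(x,c_0r)\subset Q(x,r)\subset B(x,r/8).
\]
For a cube $Q\Subset D$ with $\sigma(Q)>0$, let $f_Q$ be the $\sigma$-average of $f$ on $Q$. Let $f_{Q,j}$ be the conditional expectation of $f1_Q$ on the $j$-th generation of subcubes of $Q$, and set $\Delta_{Q,j}=f_{Q,j+1}-f_{Q,j}$. Define
\[
\osc(Q)^2=\frac1{\sigma(Q)}\sum_{j\ge0}2^{-j/2}\|\Delta_{Q,j}\|_{L^2(\sigma)}^2 .
\]
Since martingale differences are orthogonal and $0\le f\le1$, within each grid
\begin{equation}\label{carleson}
\sum_{Q\subset Q_0}\osc(Q)^2\sigma(Q)\le C\sigma(Q_0).
\end{equation}
We call $x\in\Gamma$ \emph{good} if:
\begin{enumerate}
\item[(G1)] $\sigma(B(x,r))\ge r^{n+1}$ for all small $r$;
\item[(G2)] $\fint_{B(x,r)}|f-f(x)|\,d\sigma\to0$ as $r\to0$, and $f_Q\to f(x)$ as $Q\ni x$ shrinks in any of the grids;
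\item[(G3)] the sum of $\osc(Q)^2$ over the small cubes containing $x$ is finite.
\end{enumerate}
By differentiation of measures and \eqref{carleson}, $\sigma$-almost every point of $\Gamma$ is good. At a good point, $\mu^+$ and $\mu^-$ give comparable mass to all small balls centered at $x$ and to all small cubes containing $x$, with constants depending on $f(x)$.

\begin{proposition}\label{onescale}
For $\sigma$-almost every $x\in\Gamma$ we have $\liminf_{r\to0}\E(x,r)=0$.
\end{proposition}

\begin{proof}
Fix $m$, and let $Z$ be the set of $z$ with $B(z,1/m)\Subset D$ and $\E(z,r)\ge1/m$ for all $r\le1/m$. Since $\E(\cdot,r)$ is upper semicontinuous, $Z$ is Borel. Suppose $\sigma(Z\cap\Gamma)>0$, and let $x$ be a good point which is a $\sigma$-density point of $Z$.

Write $M^\pm(r)=\sup_{B(x,r)}u^\pm$. By (G1), (G2) and \eqref{cacc}, there is $N$ such that $r^{-N}M^+(r)M^-(r)\to\infty$ as $r\to0$. We may therefore choose $r_i\to0$ at which this quantity is at least half its supremum over $[r_i,1/m]$. As $M^\pm$ are nondecreasing, it follows that
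\[
M^\pm(Rr_i)\le2R^NM^\pm(r_i)\qquad\text{for }1\le R\le(mr_i)^{-1}.
\]
By Lemma \ref{compact}, $u^\pm(x+r_i\,\cdot)/M^\pm(r_i)$ subconverge to subsolutions $v^\pm$ for $\A^\pm(x,\cdot)$, with $v^+v^-=0$ a.e. Neither is zero, by \eqref{sup}. So neither is constant, and both have nonzero Riesz measure. By (G2) these measures are proportional. After multiplying $v^-$ by a constant, they are equal to one measure $\mu$.

Lemma \ref{matched} provides rescalings of $(v^+,v^-)$, with centers $y_j$ and radii $\rho_j$, which converge to a flat pair. Their Riesz measures converge to a measure whose support contains $0$. Moving $y_j$ by $o(\rho_j)$, we may assume that $y_j\in\supp\mu$. Since $x$ is a density point of $Z$, each $y_j$ is a limit of points of $(Z-x)/r_i$. (This passage to tangents of tangents goes back to Preiss \cite{Pr}.)

A diagonal argument now gives $z_j\in Z$ with $z_j\to x$, and $s_j\to0$, such that rescalings of $(u^+,u^-)$ with center $z_j$ and radius $s_j$ converge in $L^1_{loc}$ to a flat pair. They are locally uniformly bounded by \eqref{sup}, and a flat pair consists of phases. By Lemma \ref{compact}(3) the gradients converge strongly. Hence $\E(z_j,s_j)\to0$, contradicting $z_j\in Z$.
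\end{proof}

\subsection{Small oscillation implies flatness}\label{sec:est}

From now on we fix a good point $x$, and constants may also depend on $f(x)$. Given a competitor $(a^\pm,e)$ at $(x,r)$, we replace $u^\pm$ and $\A^\pm$ by
\[
\frac{u^\pm(x+ry)}{a^\pm r},\qquad\frac{\A^\pm(x+ry,\xi)}{\kappa^\pm(e)},\qquad\text{where }\kappa^\pm(e)=\A^\pm(x,e)\cdot e\approx1,
\]
and keep the same letters. If $\mu_r^\pm$ are the images of $\mu^\pm$ under $y\mapsto(y-x)/r$, the new Riesz measures are
\[
\tilde\mu^\pm=\lambda^\pm\mu_r^\pm,\qquad\lambda^\pm=\big(r^{n-1}(a^\pm)^{p_\pm-1}\kappa^\pm(e)\big)^{-1}.
\]
Set $\tilde\sigma=\tilde\mu^++\tilde\mu^-$ and
\[
w=u^+-u^-,\qquad\ell(y)=e\cdot y+\fint_{B_1}w,\qquad\phi=w-\ell,\qquad\chi=1_{\{w>0\}}.
\]
Then $t=|\nabla\phi|$ and $E=\fint_{B_1}G$. The frozen operators $\B^\pm=\A^\pm(0,\cdot)$ satisfy $\B^\pm(e)\cdot e=1$. Using the sign $+$ where $\chi=1$ and the sign $-$ where $\chi=0$, define
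\[
H=\B^\pm(\nabla w)-\B^\pm(e),\qquad R=\A^\pm(y,\nabla w)-\B^\pm(\nabla w).
\]
By \eqref{dini} and \eqref{mono},
\begin{equation}\label{HR}
H\cdot\nabla\phi\ge cG,\qquad|H|\le Ct(1+t)^{p-2},\qquad|R|\le C\varpi(r)(1+t)^{p-1}.
\end{equation}

We record how \eqref{phase} is used. If $\zeta$ and $g$ are Lipschitz and $\zeta$ has compact support in $B_1$, then
\begin{equation}\label{test}
\int\A^\pm(y,\nabla u^\pm)\cdot\nabla\big(\zeta g(\phi)\big)=-\int\zeta g(-\ell)\,d\tilde\mu^\pm .
\end{equation}
Indeed, $\nabla u^\pm=0$ a.e. where $u^\pm=0$, so on the left we may replace $\phi$ by $\pm u^\pm-\ell$. The function $\psi=\zeta\,[g(\pm u^\pm-\ell)-g(-\ell)]$ is in $W^{1,p_\pm}$, and $|\psi|\le\zeta_1u^\pm$ for some $\zeta_1\in C_c^\infty(B_1)$. Testing with the two nonnegative functions $\zeta_1u^\pm+\psi$ and $\zeta_1u^\pm-\psi$, and using \eqref{phase}, shows that $\psi$ contributes nothing. This proves \eqref{test}.

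Part (2) of the next lemma is the passage from oscillation to flatness. Part (3) is a trace inequality for $\tilde\sigma$, which needs no regularity of this measure.

\begin{lemma}\label{basic}
Suppose $E\le1$, and let $P=\{\ell=0\}$.
\begin{enumerate}
\item We have $|\phi|\le C$ in $B_{3/4}$ and $\|\phi\|_{L^2(B_{3/4})}\le CE^{1/2}$. For a sequence of competitors with $E_i\le C\eps_i^2$ and $\eps_i\to0$, the functions $\phi_i^2/\eps_i^2$ are uniformly integrable on $B_{3/4}$.
\item If $\zeta$ is Lipschitz and supported in $B_{2/3}$, then
\[
\Big|\int\zeta\,d\tilde\mu^\pm-\int_P\zeta\,d\Hn\Big|\le C\Lip(\zeta)\big(E^{1/2}+\varpi(r)\big).
\]
\item We have $\int_{B_{1/2}}\ell^2\,d\tilde\sigma\le CE$. If $B(z,2\rho)\subset B_1$, then
\[
\inf_{b\in\mathbb R}\int_{B(z,\rho)}|\ell-b|^2\,d\tilde\sigma\le C\rho\int_{B(z,2\rho)}G .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g_1=t1_{\{t\le1\}}$ and $g_2=t1_{\{t>1\}}$, restricted to $B_1$. Then $\|g_1\|_2^2+\|g_2\|_1\le CE$. Since $\phi$ has mean zero, $|\phi|\le C(I_1g_1+I_1g_2)$, where $I_1$ is the Riesz potential. In $B_1$,
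\[
\|I_1g_1\|_{2+1/n}\le CE^{1/2},\qquad\|I_1g_2\|_{1+1/n}\le CE .
\]
Thus $\|w\|_{L^1(B_1)}\le C$, and \eqref{sup} bounds $u^\pm$ in $B_{3/4}$. In that ball we may therefore replace $I_1g_2$ by $\min(I_1g_2,1)$, whose square has integral at most $CE^{1+1/n}$. This proves (1).

(2) Let $\chi_0=1_{\{\ell>0\}}$ and $\Phi=\frac12w_+^2-\ell w_++\frac12\ell_+^2$. Checking signs, we find $0\le\Phi\le\phi^2/2$. Differentiating,
\[
|\ell|\,|\chi-\chi_0|=\ell(\chi_0-\chi)=\partial_e\Phi-\chi\phi\,\partial_e\phi .
\]
Integrate against a cutoff between $B_{2/3}$ and $B_{3/4}$. By (1),
\[
\int_{B_{2/3}}|\ell|\,|\chi-\chi_0|\le C\int_{B_{3/4}}(\phi^2+|\phi|t)\le CE .
\]
A subset of $B_1$ of measure $m$ has $\int|\ell|\ge cm^2$, so $\int_{B_{2/3}}|\chi-\chi_0|\le CE^{1/2}$. Now
\[
\int\zeta\,d\tilde\mu^+=-\int\chi\,(\B^+(e)+H+R)\cdot\nabla\zeta,\qquad\int_P\zeta\,d\Hn=-\int\chi_0\,\B^+(e)\cdot\nabla\zeta ,
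\]
and $\int_{B_1}(|H|+|R|)\le C(E^{1/2}+\varpi(r))$ by \eqref{HR}. The proof for $\tilde\mu^-$ is the same, with $1-\chi$ and $1-\chi_0$.

(3) Let $m$ be the mean of $\phi$ on $B'=B(z,2\rho)$ and put $\Theta=\min(|\phi-m|,\rho)$. The potential estimate from (1), used in $B'$, gives $\int_{B'}\Theta^2\le C\rho^2\int_{B'}G$. Apply \eqref{test} to $\zeta\Theta^2$, where $\zeta$ is a cutoff between $B(z,\rho)$ and $B'$. Treating $t\le1$ and $t>1$ separately, we get
\begin{align*}
\int_{B(z,\rho)}\min(|\ell+m|,\rho)^2\,d\tilde\sigma&\le C\int_{B'}(1+t)^{p-1}\Big(\Theta t+\frac{\Theta^2}{\rho}\Big)\\
&\le C\int_{B'}\Big(\frac{\Theta^2}\rho+\rho G\Big)\le C\rho\int_{B'}G .
\end{align*}
The closure of $\ell(B(z,\rho))$ is an interval of length $2\rho$. If $b$ is its point nearest to $-m$, then $|\ell-b|\le2\min(|\ell+m|,\rho)$ on $B(z,\rho)$. This gives the second estimate. For the first, take $B'=B_1$, so that $m=0$, and note that $|\ell|\le1$ in $B_{1/2}$.
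\end{proof}

The approximating planes cannot drift away from a good point.

\begin{lemma}\label{center}
Consider competitors at $(x,r_i)$ with $r_i\to0$ and $E_i\to0$. Then $\lambda_i^+\approx\lambda_i^-$ for large $i$, and $\ell_i(0)\to0$. In particular $w_i-e_i\cdot y\to0$ in $L^1(B_1)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a radial nonincreasing cutoff between $B_{1/2}$ and $B_{2/3}$. Since $|\ell_i(0)|<1/4$, Lemma \ref{basic}(2) gives $\int\zeta\,d\tilde\mu_i^\pm\approx1$. As $x$ is good, $\int\zeta\,d\mu_{r_i}^+\approx\int\zeta\,d\mu_{r_i}^-$. Hence $\lambda_i^+\approx\lambda_i^-$, and $\tilde\mu_i^+(B_\rho)\approx\tilde\mu_i^-(B_\rho)$ for all $\rho\le1$.

Suppose $\ell_i(0)\ge\delta>0$ along a subsequence. Then $u_i^+\ge\delta/2$ in $B_{\delta/4}$ outside a set of measure $o(1)$, while $u_i^-\le C$. A rescaled Lemma \ref{dg} shows that $u_i^-$ vanishes near the origin. Then $\mu^-$ vanishes near $x$, which is false at a good point. The case $\ell_i(0)\le-\delta$ is symmetric.
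\end{proof}

We can now use the cancellation in $f$. Let $Q=Q(x,r)$ and define
\[
h=\frac{\mu^+(Q)}{\mu^-(Q)},\qquad\gamma=\frac{h\lambda^+}{\lambda^-},\qquad\nu=\tilde\mu^+-\gamma\tilde\mu^- .
\]
We call the competitor \emph{balanced} if $\gamma=1$, and we write $\osc(x,r)=\osc(Q)$.

\begin{lemma}\label{mart}
Suppose that $r$ is small, $E\le1$ and $\lambda^+\approx\lambda^-$. If $\zeta$ is Lipschitz and supported in $B_{c_0}$, then
\[
\Big|\int\zeta\,d\nu\Big|\le C\Lip(\zeta)\osc(x,r),\qquad\Big|\int\zeta\ell\,d\nu\Big|\le C\Lip(\zeta)\osc(x,r)\,E^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $\Lip(\zeta)=1$. Transport $Q$ and $f$ to the rescaled picture, and let $\hat\sigma=\lambda^+(\mu_r^++\mu_r^-)\approx\tilde\sigma$. Then $\nu=(1+h)(f-f_Q)\hat\sigma$, with $h\approx1$. Also $\hat\sigma(Q)\le C$ by Lemma \ref{basic}(2).

On $Q$ we have $f-f_Q=\sum_j\Delta_{Q,j}$, and $\Delta_{Q,j}$ has mean zero on every subcube $Q'$ of generation $j$. So for any bounded $\psi$ supported in $Q$,
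\begin{equation}\label{martsum}
\Big|\int\psi\,d\nu\Big|\le C\sum_{j\ge0}\|\Delta_{Q,j}\|_{L^2(\hat\sigma)}V_j^{1/2},\qquad V_j=\sum_{Q'}\inf_b\int_{Q'}|\psi-b|^2\,d\tilde\sigma .
\end{equation}
For $\psi=\zeta$ we have $V_j\le C4^{-j}$. For $\psi=\zeta\ell$, let $z$ be the center of $Q'$ and write
\[
\zeta\ell-\zeta(z)b=\zeta(z)(\ell-b)+(\zeta-\zeta(z))\ell .
\]
Apply Lemma \ref{basic}(3) with $\rho=\operatorname{diam}Q'$. The balls $B(z,2\rho)$ lie in $B_1$ and have bounded overlap, so $V_j\le C(2^{-j}+4^{-j})E$. In both cases the claim follows from \eqref{martsum} and the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Decay of the excess}

The next proposition is the main step.

\begin{proposition}\label{decay}
Let $x$ be a good point. There are $\theta\in(0,1)$, $\eps_0>0$ and $C_0$ such that, if $r\le\eps_0$ and $\E(x,r)\le\eps_0$, then
\[
\E(x,\theta r)\le\tfrac12\E(x,r)+C_0\big(\osc(x,r)^2+\varpi(r)^2\big).
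\]
\end{proposition}

\begin{proof}
We fix $\theta\le c_0/2$, to be chosen at the end, and argue by contradiction. The constants $C$ below do not depend on $\theta$. If the conclusion fails, there are $r_i\le1/i$ with $\E(x,r_i)\le1/i$ and
\[
\eps_i^2:=\E(x,\theta r_i)>\tfrac12\E(x,r_i)+i\big(\osc(x,r_i)^2+\varpi(r_i)^2\big).
\]
Choose competitors at $(x,r_i)$ with $E_i\le2\min(\eps_i^2,1/i)$. By Lemma \ref{center}, for large $i$ they are also competitors at $(x,\theta r_i)$. Thus $\eps_i^2\le\theta^{-n}E_i\to0$, and
\begin{equation}\label{small}
\osc(x,r_i)+\varpi(r_i)=o(\eps_i).
\end{equation}
We pass to subsequences freely, assume that $e_i\to e_\infty$, and often omit the index $i$.

\emph{Step 1: balancing.} Suppose we change $a^\pm$ by factors $1+O(\eps_i)$, and $e$ by $O(\eps_i)$. Then the new $t$ is at most $C(t+\eps_i)$, so the new energy is at most $C\eps_i^2$. For large $i$ the new triple is still a competitor, by Lemma \ref{center}.

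Use Lemma \ref{basic}(2) and Lemma \ref{mart} with a fixed cutoff between $B_{c_0/2}$ and $B_{c_0}$. Since $\ell_i(0)\to0$, they give $|\gamma-1|\le C\eps_i$. After changing $a^-$, we may thus assume that the competitors are balanced and that $E_i\le C\eps_i^2$.

\emph{Step 2: the equation for $\phi$.} The vector $\tau=\B^+(e)-\B^-(e)$ is orthogonal to $e$. Let $S$ be the antisymmetric matrix $S\xi=(\tau\cdot\xi)e-(e\cdot\xi)\tau$. Since $Se=-\tau$ and $\nabla u^+=\chi(e+\nabla\phi)$,
\begin{equation}\label{flux}
\A^+(y,\nabla u^+)-\A^-(y,\nabla u^-)+S\nabla u^+=\B^-(e)+H+\chi S\nabla\phi+R .
\end{equation}
The field $S\nabla u^+$ is divergence free. Also $S\nabla u^+\cdot\nabla(\zeta w)=\frac12S\nabla(u^+)^2\cdot\nabla\zeta$, which has integral zero. Hence \eqref{test} and \eqref{flux} give, for $\zeta\in C_c^\infty(B_{c_0})$ and $b\in\mathbb R$,
\begin{align}
\int(H+\chi S\nabla\phi+R)\cdot\nabla\zeta&=-\int\zeta\,d\nu,\label{eq1}\\
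\int(H+\chi S\nabla\phi+R)\cdot\nabla\big(\zeta(\phi-b)\big)&=\int\zeta(\ell+b)\,d\nu .\label{eq2}
\end{align}

\emph{Step 3: the limit.} The fields $\eps_i^{-1}\nabla\phi_i1_{\{t\le1\}}$ are bounded in $L^2(B_1)$, and for each $\delta>0$
\begin{equation}\label{tail}
\eps_i^{-1}\int_{B_1\cap\{t>\delta\}}(t+|H|)\le C_\delta\,\eps_i\to0 .
\end{equation}
By Rellich's theorem and Lemma \ref{basic}(1), $\phi_i/\eps_i\to\psi$ in $L^2(B_{3/4})$, where $\|\psi\|_{W^{1,2}(B_1)}\le C$. Moreover $\eps_i^{-1}\nabla\phi_i1_{\{t\le1\}}\rightharpoonup\nabla\psi$ in $L^2$. By Lemma \ref{center}, $\chi_i\to1_{\{y\cdot e_\infty>0\}}$ in measure.

Divide \eqref{eq1} by $\eps_i$. We linearize $H$ where $t\le\delta$, use \eqref{tail} elsewhere, and then let $\delta\to0$. The terms with $R$ and $\nu$ vanish in the limit, by \eqref{HR}, \eqref{small} and Lemma \ref{mart}. We obtain
\begin{equation}\label{lin}
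\dv(M\nabla\psi)=0\ \text{ in }B_{c_0},\qquad M=\begin{cases}D\B^+(e_\infty)+S&\text{if }y\cdot e_\infty>0,\\ D\B^-(e_\infty)&\text{if }y\cdot e_\infty<0,\end{cases}
\end{equation}
where $\B^\pm$ and $S$ now denote the limits. As $S$ is antisymmetric, $M$ is uniformly elliptic.

Taking tangential difference quotients, and then using the equation on each side, we see that $\psi$ is smooth up to the hyperplane from both sides. Its $C^2$ norm is at most $C$ on each half of $B_{c_0/2}$. Both $\psi$ and $e_\infty\cdot M\nabla\psi$ are continuous across the hyperplane. In particular, if one of the one-sided gradients of $\psi$ vanishes at $0$, then so does the other.

\emph{Step 4: a better competitor.} Write the gradient of $\psi$ at $0$ from the side $y\cdot e_\infty>0$ as $q+se_\infty$, with $q\perp e_\infty$. Replace $e_i$ by $(e_i+\eps_iq)/|e_i+\eps_iq|$ and $a_i^+$ by $a_i^+/(1-\eps_is)$. Then replace $a_i^-$ by the number $a_i^-/(1-\eps_is_i)$ which makes the competitor balanced. Since $\kappa^\pm$ are $C^1$ on the sphere, $|s_i|\le C$, and we may assume $s_i\to s'$.

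By Step 1 the new energies are at most $C\eps_i^2$, so Steps 2 and 3 apply to the new competitors. Up to an additive constant, the new limit is
\[
\psi-q\cdot y-s(y\cdot e_\infty)_++s'(y\cdot e_\infty)_- .
\]
It solves \eqref{lin}, and its gradient at $0$ vanishes from one side, hence from both. From now on all notation refers to the new competitors, so that
\begin{equation}\label{quad}
|\psi(y)-\psi(0)|\le C|y|^2\qquad\text{in }B_{c_0/2}.
\end{equation}

\emph{Step 5: the energy.} Let $\rho\le c_0/2$. Use \eqref{eq2} with $b=\eps_i\psi(0)$ and a cutoff $\zeta$ between $B_{\rho/2}$ and $B_\rho$. By Lemma \ref{mart} and \eqref{small}, the right side is $o(\eps_i^2)$. By \eqref{HR} and Lemma \ref{basic}(1), the term with $R$ is at most $C_\rho\varpi(r_i)\eps_i=o(\eps_i^2)$. Since $S\nabla\phi\cdot\nabla\phi=0$, we get
\begin{equation}\label{cacc2}
\int_{B_{\rho/2}}G\le\frac C\rho\int_{B_\rho}|\phi-b|\,(t+|H|)+o(\eps_i^2).
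\end{equation}
The set $\{t>1\}$ contributes $o(\eps_i^2)$ to the right side. Indeed, $\phi-b$ is bounded, so on this set, for any $\delta>0$,
\[
|\phi-b|\,(t+|H|)\le C\delta G+C_\delta1_{\{|\phi-b|>\delta\}},
\]
and $|B_{3/4}\cap\{|\phi-b|>\delta\}|=o(\eps_i^2)$ by the uniform integrability in Lemma \ref{basic}(1). On $\{t\le1\}$ we have $t+|H|\le CG^{1/2}$.

Let $J(\rho)=\limsup_i\eps_i^{-2}\fint_{B_\rho}G$. Then \eqref{quad}, \eqref{cacc2} and the Cauchy-Schwarz inequality give
\[
J(\rho/2)\le C\rho\,J(\rho)^{1/2},\qquad J(c_0/2)\le C .
\]
By induction over dyadic radii, $J(\rho)\le C\rho^2$ for all $\rho\le c_0/2$. On the other hand, by Lemma \ref{center} our competitors are admissible at $(x,\theta r_i)$ for large $i$. The definition of $\eps_i$ therefore forces $J(\theta)\ge1$. This is a contradiction if $\theta$ was chosen with $C\theta^2<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
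Let $x$ be a good point at which Proposition \ref{onescale} holds. By (G3) and \eqref{dini}, we may choose $r_*\le\eps_0$ with $\E(x,r_*)\le\eps_0$ and with $C_0(\osc(x,r)^2+\varpi(r)^2)\le\eps_0/2$ for all $r\le r_*$. By induction, Proposition \ref{decay} applies at every $r_k=\theta^kr_*$. Summing,
\[
\sum_k\E(x,r_k)\le2\eps_0+2C_0\sum_k\big(\osc(x,r_k)^2+\varpi(r_k)^2\big).
\]
Each cube equals $Q(x,r_k)$ for a bounded number of $k$. So the right side is finite, by (G3) and \eqref{dini}.
\end{proof}

\section{Application to the two-phase problem for $p$-harmonic measure}

We can now state our main result.

\begin{theorem}\label{main}
Let $1<p_+,p_-<\infty$, and let $u^\pm$ be disjoint phases in $D\subset\rn$ for operators $\A^\pm$ of $p_\pm$-Laplace type. Suppose their Riesz measures $\mu^\pm$ are mutually absolutely continuous on a Borel set $\Sigma$. Then $\mu^+|_\Sigma$ and $\mu^-|_\Sigma$ are $(n-1)$-rectifiable.
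\end{theorem}

For the proof we need the $\alpha$-numbers, introduced by Tolsa \cite{To}, in the normalization of \cite{ATT}. For a Radon measure $\mu$ and $x\in\supp\mu$, set
\[
\alpha_\mu(x,r)=\frac1{r\,\mu(B(x,r))}\inf_{c,P}\ \sup_\zeta\Big|\int\zeta\,d\mu-c\int_P\zeta\,d\Hn\Big| .
\]
The infimum is over $c\ge0$ and hyperplanes $P$. The supremum is over $1$-Lipschitz functions supported in $B(x,r)$.

\begin{theorem}[{\cite[Theorem I]{ATT}}]\label{att}
Let $\mu$ be a Radon measure on $\rn$ and let $F$ be a Borel set. Suppose that for every $x\in F$
\[
\int_0^1\alpha_\mu(x,r)^2\,\frac{dr}r<\infty\qquad\text{and}\qquad\limsup_{r\to0}\frac{\mu(B(x,2r))}{\mu(B(x,r))}<\infty .
\]
Then $\mu|_F$ is $(n-1)$-rectifiable.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\sigma(\Sigma\setminus\Gamma)=0$, it is enough to treat $\Gamma$. Let $x$ be a good point at which Theorem \ref{flat} holds, and put $r_k=\theta^kr_*$. Choose competitors at $(x,r_k)$ with $E_k\le\E(x,r_k)+2^{-k}$, and normalize them as in Section \ref{sec:est}.

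By Lemma \ref{center}, the distance from the origin to the hyperplanes $P_k$ tends to zero. Lemma \ref{basic}(2) then shows that, for large $k$,
\[
\lambda_k^+\,\mu^+(B(x,r))\approx1\qquad\text{for }\theta r_k/4\le r\le r_k/2,
\]
with constants depending on $\theta$. This gives the doubling condition at $x$. The same lemma gives
\[
\alpha_{\mu^+}(x,r)\le C_\theta\big(E_k^{1/2}+\varpi(r_k)\big)\qquad\text{for }r_{k+1}/4\le r\le r_k/4 .
\]
The right side is square summable in $k$, and $\alpha_{\mu^+}\le1$ at all scales. We may therefore apply Theorem \ref{att} to the restriction of $\mu^+$ to any ball compactly contained in $D$. It follows that $\mu^+|_\Gamma$ is $(n-1)$-rectifiable. So is $\mu^-|_\Gamma$, which is absolutely continuous with respect to it.
\end{proof}

In the language of domains we obtain the following. For two copies of the Laplacian it is the theorem of \cite{AMTV}.

\begin{corollary}
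Let $\Omega^\pm\subset\rn$ be disjoint open sets, and let $\mu^\pm$ be $\A^\pm$-harmonic measures for $\Omega^\pm$, as in Remark \ref{domains}. If $\mu^\pm$ are mutually absolutely continuous on a Borel set $\Sigma$, then there is a countably $(n-1)$-rectifiable set $\Sigma_0\subset\Sigma$ with $\mu^\pm(\Sigma\setminus\Sigma_0)=0$, on which $\mu^+$, $\mu^-$ and $\Hn$ are mutually absolutely continuous. In particular, if $\partial\Omega^+\cap\partial\Omega^-$ is purely $(n-1)$-unrectifiable, then $\mu^+\perp\mu^-$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, $\mu^+|_\Sigma=g\,\Hn|_F$ for a countably rectifiable set $F\subset\Sigma$ and a Borel function $g\ge0$. Take $\Sigma_0=F\cap\{g>0\}$. For the last statement, apply this with $\Sigma=\Gamma\cap\partial\Omega^+\cap\partial\Omega^-$.
\end{proof}

Theorem \ref{flat} also leaves no room for a third phase. For harmonic measure this is due to Tsirelson \cite{Ts}, with an analytic proof by Tolsa and Volberg \cite{TV}.

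\begin{corollary}\label{three}
Let $u^1,u^2,u^3$ be pairwise disjoint phases, for any three operators of $p$-Laplace type with possibly different exponents. If their Riesz measures are mutually absolutely continuous on a Borel set $\Sigma$, then all three vanish on $\Sigma$.
\end{corollary}

\begin{proof}
Theorem \ref{flat} applies to $(u^1,u^2)$ at $\mu^3$-almost every $x\in\Sigma$. For any competitor, $\nabla w=0$ and hence $t=1$ a.e. on $\{u^3>0\}$. So $\{u^3>0\}$ has density zero at $x$. By \eqref{fast} and \eqref{cacc}, $\mu^3(B(x,r))=O(r^{n+1})$. The set of such points is $\mu^3$-null.
\end{proof}

We close by noting that some quantitative hypothesis such as \eqref{dini} is necessary. There are linear operators with continuous coefficients in a half-plane whose elliptic measure is singular with respect to length \cite{CFK}. Reflecting such an operator, together with its Green function, produces disjoint phases with $\mu^+=\mu^-$ for which the conclusion of Theorem \ref{main} fails. The square Dini condition is the classical threshold for absolute continuity in a half-space \cite{FJK}. Theorem \ref{main} shows that it suffices in the two-phase problem with no assumption on the boundary. It is a condition on a uniform modulus of continuity, so our theorem does not contain the mean oscillation results of \cite{MMP}.

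\end{document}
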